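# Elastodynamic contact below the Rayleigh speed: well-posedness, edge asymptotics and approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study frictionless dynamic contact between a purely elastic body in $\mathbb R^3$ and a rigid obstacle. For nondegenerate contact zones whose boundary moves more slowly than the Rayleigh speed, we prove local existence, uniqueness and stability, without viscosity or a modified contact law. The contact front is smooth and is determined by the vanishing of the leading edge singularity. Under slow loading the solution exists along any given nondegenerate quasistatic evolution and converges to it. Uniqueness holds among all weak solutions that satisfy an energy inequality in slowly moving frames. We also obtain convergence rates for the penalty method and for finite elements on moving meshes.

## 1 Introduction

Near the edge of a fixed screen, solutions of the wave equation have the square-root singularities known from elliptic problems. Gimperlein, Meyer, Özdemir, Stark and Stephan [12] used these expansions to analyze graded meshes for time domain boundary elements. They included the Dirichlet-to-Neumann operator because of its role in dynamic contact, for instance between a tire and the road. In contact, however, the screen is the contact zone, which is unknown and moves.

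The resulting dynamic Signorini problem is a long-standing problem of contact mechanics [7, 8]. For the scalar wave equation, Lebeau and Schatzman [15] proved existence and uniqueness in a half-space, and Kim [14] proved existence in bounded domains. The error analysis in [13] rests on the half-space theory. Weak solutions exist for viscoelastic materials [8, 16]. For a purely elastic body in three dimensions there are numerical methods [2] and explicit solutions [4], but we know of no published well-posedness theorem that allows the contact zone to vary.

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain. We split its boundary components into a contact part $\Gamma$, with inward normal $N$, and a clamped part $\Gamma_D$, which may be empty. With $\sigma(u)=\lambda(\operatorname{div}u)I+\mu(\nabla u+\nabla u^\top)$, $\mu>0$ and $3\lambda+2\mu>0$, we consider

$$
\begin{aligned}
&\rho\,\partial_t^2u-\operatorname{div}\sigma(u)=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma_D,\\
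&\sigma(u)N=-pN,\quad g:=g_0+u\cdot N\ge0,\quad p\ge0,\quad pg=0\ \text{ on }\Gamma .
\end{aligned}\tag{1}
$$

The load $f$ and the distance $g_0$ to the obstacle are smooth in space and time. We call $g$ the gap and $p$ the pressure.

The scalar theory uses the positivity of the Dirichlet-to-Neumann operator, which fails for (1). Let $c_S^2=\mu/\rho$, $c_P^2=(\lambda+2\mu)/\rho$ and $\alpha_{S,P}=(1-V^2/c_{S,P}^2)^{1/2}$. On a half-space, for waves of tangential frequency $\xi$ and speed $|V|<c_S$, the map from normal displacement to pressure has the symbol $\Lambda(V)|\xi|$, where

$$
\Lambda(V)=\mu\,\frac{4\alpha_P\alpha_S-(1+\alpha_S^2)^2}{\alpha_P(1-\alpha_S^2)}.\tag{2}
$$

It changes sign at the Rayleigh speed $c_R$, the only zero of $\Lambda$ in $(0,c_S)$ [1].

We call a solution *regular* if the boundary of the contact zone, the *front*, is smooth and slower than $c_R$, and if $p$ and $g$ vanish there at the Hertzian rates $d^{1/2}$ and $d^{3/2}$ in the distance $d$ (Definition 2). Initial data are prescribed through a history on $[t_0,0]$, $t_0<0$, such as a state of rest.

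**Theorem A.** *a) Let $\rho>0$. Every regular solution on $[t_0,0]$ extends to a regular solution on $[t_0,T]$ for some $T>0$.*

*b) Let $\rho>0$, let $u^0$ be a regular solution on $[t_0,T]$, and let $f_1,g_1$ be smooth and vanish for $t\le0$. For small $|\eta|$ the data $f+\eta f_1$, $g_0+\eta g_1$ admit a regular solution on all of $[t_0,T]$ which equals $u^0$ for $t\le0$.*

*c) Let $\Gamma_D\neq\emptyset$, and let $u^0$ be a regular solution on $[t_0,T]$ for $\rho=0$, with $u^0,f,g_0$ constant in time for $t\le0$. For small $\rho>0$ there is a regular solution $u^\rho$ on all of $[t_0,T]$ which equals $u^0$ for $t\le0$. It satisfies $\sup_t\|u^\rho-u^0\|_{H^1}\le C\rho$, and its front converges in $C^\infty$ as $\rho\to0$.*

After rescaling time, part c) concerns slow loading over times of order $\rho^{-1/2}$. It justifies the quasistatic approximation, even when the contact zone changes by a large amount.

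A weak solution is *admissible* if contact produces no energy in any frame moving more slowly than $c_R$ (Definition 8). This covers every weak solution with $p\in L^2$ and $g\in H^1$ on $(0,T)\times\Gamma$ that attains its initial data in the energy norm.

**Theorem B.** *Let $\rho>0$. A regular solution on $[t_0,T]$ is the only admissible weak solution on $[0,T]$ with the same data and the same displacement and velocity at $t=0$. It is stable in the energy norm under perturbations of the initial state and the load.*

**Corollary C.** *Let $s<\frac12$. As long as a regular solution exists, the penalty approximations with $p=g_-/\varepsilon$ converge to it in the energy norm with error $O(\varepsilon^s)$. Their finite element semidiscretizations on the moving meshes of Section 5, with $\varepsilon\simeq h$, have error $O(h^s)$.*

**Remark D.** The speed limit is intrinsic: a front with Hertzian asymptotics cannot have speed in $(c_R,c_S)$. This obstruction is known in mechanics [11, 19] and is recovered in Section 4.1. Our results do not cover the first instant of an impact, where the front is supersonic, or changes in the topology of the contact zone. Convergence on fixed meshes is not proved.

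For existence, we prescribe the front and solve a linear mixed problem. Its solution has an edge singularity $Kd^{1/2}$, and we solve $K=0$ for the front. The map from the front to $K$ is nonlocal and loses derivatives, but at its zeros its linearization is a multiplication operator. For uniqueness, we measure the energy in a frame which outruns the front. In that frame the contact zone recedes, so the contact terms have a sign. The energy remains positive because the frame is slower than $c_R$.

Several tools come from elsewhere. Schaeffer [18] applied Nash–Moser iteration to the static obstacle problem, and our iteration is modeled on [17, 21]. We also use Alinhac's good unknown [3], Wiener–Hopf factorization [9], changes of variables as for moving cracks [6], relative energies [5] and Falk's treatment of discrete constraints [10].

*Outline.* Section 2 introduces moving frames and regular solutions. Section 3 treats the mixed problem for a prescribed front. Section 4 derives its edge expansion and proves Theorem A. Stability and numerical approximation are the subject of Section 5.

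## 2 Moving frames and regular solutions

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the product and norm of $L^2(\Omega)$, and set

$$
a(v,w)=\int_\Omega\sigma(v):\nabla w,\qquad H^1_D=\{v\in H^1(\Omega)^3:v|_{\Gamma_D}=0\},\qquad \gamma v=v\cdot N|_\Gamma .
$$

The normal $N$ is extended smoothly to $\overline\Omega$. Choose a smooth $\psi(t)$, linear in $g_0(t)$, with $\psi=g_0N$ and $\sigma(\psi)N=0$ on $\Gamma$, and $\psi=0$ near $\Gamma_D$. Replacing $u$ by $u+\psi$ and changing $f$, we assume from now on that $g_0=0$, so that $g=\gamma u$.

A smooth vector field $b(t,\cdot)$ on $\overline\Omega$ is *slow* if it is tangent to $\partial\Omega$ and $|b|<c_R$. For $\rho=0$ we put $c_R=\infty$.

**Lemma 1.** *For slow $b$ there are $c,C>0$, locally uniform in $t$, such that*

$$
a(v,v)-\rho\|b\cdot\nabla v\|^2\ge c\|v\|_{H^1}^2-C\|v\|^2\qquad\text{for all }v\in H^1(\Omega)^3.\tag{3}
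$$

*Proof.* For $\rho=0$ this is Korn's inequality. Otherwise, consider first a half-space and take the tangential Fourier transform. For $|\xi|=1$ the form $a$ defines a self-adjoint operator on the half-line with essential spectrum $[\rho c_S^2,\infty)$. Its only eigenvalue below this is $\rho c_R^2$. Hence $a(v,v)\ge\rho c_R^2\|\nabla_{\rm tan}v\|^2$.

For constant tangential $b$, the left side of (3) is therefore at least $(1-|b|^2/c_R^2)\,a(v,v)$, and Korn's inequality applies. In the whole space use $a(v,v)\ge\rho c_S^2\|\nabla v\|^2$. Freezing coefficients on a fine partition of unity gives (3). ∎

To $b$ we associate the derivative

$$
Xv=\partial_tv+(b\cdot\nabla)v+\big(v\cdot(b\cdot\nabla)N\big)N.\tag{4}
$$

On scalar functions $X=\partial_t+b\cdot\nabla$, so that $\gamma X=X\gamma$. Let $\Phi_t$ be the flow of $b$ from time $0$, and let the matrix $B$ solve $\partial_tB=B\,(N\otimes(b\cdot\nabla)N)\circ\Phi_t$ with $B(0)=I$. The change of frame $\mathcal Tv=B\,(v\circ\Phi_t)$ preserves $H^1_D$ and satisfies

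$$
\partial_t\mathcal T=\mathcal TX,\qquad\gamma\mathcal Tv=(\gamma v)\circ\Phi_t .
$$

**Definition 2.** A solution of (1) on a compact interval $J$ is *regular* if the following hold.

1. There is a smooth family of open sets $\omega(t)\subset\Gamma$ with smooth nonempty boundary. The velocity $V$ of $\partial\omega(t)$ along its outer conormal $\nu$ satisfies $|V|<c_R$.
2. $Z_1\cdots Z_ju\in H^2(J\times\Omega)$ for all $j\ge0$ and all smooth space-time vector fields $Z_i$ tangent to $J\times\partial\Omega$ and to the front.
3. With $d=\operatorname{dist}(\cdot,\partial\omega(t))$ and some $c>0$, we have $g=0$ and $p\ge cd^{1/2}$ in $\omega(t)$, while $p=0$ and $g\ge cd^{3/2}$ outside.

**Example** (Hertz contact; compare [4]). On a half-space let the pressure $(1-|x|^2)_+^{1/2}$ travel in the $x_1$-direction with speed $|V|<c_R$. Its Radon transform is $\frac\pi2(1-r^2)_+$. By (2), in coordinates moving with the load, it solves (1) for

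$$
g_0=\frac18\int_{S^1}\frac{(x\cdot e)^2-1}{\Lambda(Ve_1)}\,de,\qquad g=\frac18\int_{S^1}\frac{((x\cdot e)^2-1)_+}{\Lambda(Ve_1)}\,de .
$$

Here $g\simeq d^{3/2}$ near the unit circle. Cutting off away from the disc, and correcting the traction and $g_0$ there by smooth functions, gives regular solutions in bodies with a flat face. Thus all speeds below $c_R$ occur.

## 3 The mixed problem for a prescribed front

Let $u^0$ be the given solution in Theorem A and $\omega=\omega(0)$. Choose a slow field with $b=V\nu$ on its front. In case a), extend $b$ to slightly positive times.

We treat the three cases together, with $J=[t_0,T]$ and a small parameter $\eta$. In case a) $T=\eta$, and in case c) $\rho=\eta$. **All constants in Sections 3 and 4 are independent of $\eta$.**

Near $\partial\omega$ we use coordinates $(z,x,y)$. Here $z\in\partial\omega$, $y$ is the distance to $\Gamma$, and $x$ is the signed distance to $\partial\omega$ along $\Gamma$, negative in $\omega$. Displacements are identified with their components in a smooth orthonormal frame containing $N$ on $\Gamma$. Fix a cutoff $\chi(x,y)$ equal to $1$ near $0$.

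Let $|\cdot|_s$ denote the norm of $C^s(J\times\partial\omega)$. We consider smooth functions $\varphi(t,z)$ with $\varphi=0$ for $t\le t_0/2$ and $|\varphi|_2\le c_0$, where $c_0$ is small. The transformation

$$
\mathcal T_\varphi v=(\mathcal Tv)(t,z,x+\chi\varphi,y)
$$

takes the zone bounded by $\Phi_t(\{x=\varphi\})$ to the fixed zone $\omega$.

Let $H^1_\omega=\{v\in H^1_D:\gamma v=0\text{ on }\omega\}$ and $Dv=(v,\sqrt\rho\,\partial_tv,\nabla v)$. We transform the weak equation $\int a(u,w)-\rho(\partial_tu,\partial_tw)\,dt=\int(f,w)\,dt$ by $\mathcal T_\varphi$. This leads to the problem of finding $u=u[\varphi]$ with values in $H^1_\omega$, equal to $\mathcal Tu^0$ for $t\le t_0/2$, such that

$$
\mathfrak B_\varphi(u,w):=\iint\mathcal A\,Du\cdot Dw=\ell_\varphi(w)\qquad\text{for }w\in C_c^\infty((t_0,T);H^1_\omega).\tag{5}
$$

The symmetric matrix $\mathcal A$ and the density of $\ell_\varphi$ are smooth functions of time, position, $\varphi$, $\partial_t\varphi$, $\partial_z\varphi$ and $\sqrt\rho$. The block of $\mathcal A$ with two time derivatives is negative definite.

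The new frame has velocity $b+O(|\varphi|_1)$. By Lemma 1, the part of the form without time derivatives is therefore coercive on $H^1_D$ after adding $C\rho\|v\|^2$. In case c) this holds uniformly by Korn's inequality, because $\Gamma_D\ne\emptyset$.

Let $\mathcal Z$ consist of $\partial_t$ and finitely many time-independent generators of the vector fields tangent to $\partial\Omega$ and $\partial\omega$. Near the edge these are $\partial_z$, $x\partial_x$, $y\partial_x$, $y\partial_y$. They act on displacements with a zero-order correction as in (4), so that they commute with $\gamma$.

**Definition 3.** A $\varphi$-dependent function of $t$, or of $(t,z)$, with values in a Banach space $E$ is *tame in $E$* if there is an $m$ such that, for every $s$, its derivatives up to order $s$ are bounded in $E$ by $C_s(1+|\varphi|_{s+m})$. The constant may depend on a bound for $|\varphi|_m$.

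By the interpolation inequalities for $|\cdot|_s$, tameness is preserved by differentiation, by products and by composition with smooth maps.

**Lemma 4.** *a) If $v\in C^2(J;H^1_\omega)$ satisfies $\mathfrak B_\varphi(v,w)=\iint H\cdot Dw$ for all test functions in (5), then*

$$
\|Dv(t)\|\lesssim\|Dv(t_0)\|+\|H(t_0)\|+\int_{t_0}^t\|\partial_tH\|.\tag{6}
$$

*b) Problem (5) has a unique solution in $C^\infty(J;H^1_\omega)$, and for products $Z^\alpha$ of elements of $\mathcal Z$,*

$$
\sup_t\|DZ^\alpha u\|\le C_s(1+|\varphi|_{s+2}),\qquad|\alpha|\le s.
$$

*Away from $\partial\omega$, $u$ is tame in every $C^j$.*

*Proof.* a) Test with $\partial_tv$. By the symmetry of $\mathcal A$, the terms with exactly one time derivative cancel up to $O(\|Dv\|^2)$. The resulting energy, with $C\rho\|v\|^2$ added, is equivalent to $\|Dv\|^2$. The time component of $H$ contributes at most $\|\partial_tH\|\,\|\sqrt\rho\,\partial_tv\|$. For the other components integrate by parts in time. Gronwall's lemma gives (6).

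b) Subtract from $u$ an extension of $\mathcal Tu^0$ in $C^\infty(J;H^1_\omega)$. The new right side is smooth in time and vanishes for $t\le t_0/2$. Galerkin's method, with (6) applied to the time-differentiated equations, gives a solution in $C^\infty(J;H^1_\omega)$, and (6) gives uniqueness. At fixed $t$ the equation is elliptic. Difference quotients along the flows of $\mathcal Z$, which preserve $H^1_\omega$, show inductively that all $Z^\alpha u$ belong to $C^\infty(J;H^1_\omega)$.

The fields are tangential, so commuting them with (5) creates no boundary terms. Thus for $|\alpha|=s$, part a) applies to $Z^\alpha u$. Apart from derivatives of the load, $\partial_tH$ is a sum of terms $Z^\beta\mathcal A\,DZ^{\beta'}u$ with smooth factors, where $|\beta|+|\beta'|\le s+1$ and $|\beta'|\le s$.

Terms with $|\beta|\le1$ have bounded coefficients and are absorbed by Gronwall's lemma. By induction and interpolation, the others are bounded by

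$$
C(1+|\varphi|_{|\beta|+1})(1+|\varphi|_{|\beta'|+2})\le C_s(1+|\varphi|_{s+2}).
$$

Away from the edge, $\mathcal Z$ spans all tangential derivatives, and the normal derivatives follow from the equation. ∎

We may also let $\varphi$ depend on a parameter $a$ in a fixed interval, and count $a$ among the variables $t,z$. Differentiability in $a$ follows from (6) for difference quotients. The estimates above and in Section 4.1 are unchanged.

## 4 Asymptotic expansions and existence

### 4.1 Expansion at the front

We regard $(t,z)$ as parameters and work in the half-plane $\mathbb R^2_+=\{y>0\}$, with indices $i,j\in\{x,y\}$. Call a functional *mild* if it has the form

$$
w\mapsto\int_{\mathbb R^2_+}F\cdot w+H^i\cdot\partial_iw,\qquad F\text{ tame in }L^2,\quad H^i\text{ tame in }H^1.
$$

Let $\chi_0$ be a cutoff equal to $1$ near $0$ and supported in $\{\chi=1\}$. By Lemma 4 and Sobolev embedding in $z$, the function $v=\chi_0u$ and its $\mathcal Z$-derivatives are tame in $H^1(\mathbb R^2_+)$. Moving lower-order terms and derivatives in $t,z$ to the right gives

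$$
\int_{\mathbb R^2_+}\mathcal A^{ij}\partial_jv\cdot\partial_iw=\langle\pi,\gamma w\rangle+\text{mild},\qquad\operatorname{supp}\pi\subset\{x\le0\},\quad\operatorname{supp}\gamma v\subset\{x\ge0\},\tag{7}
$$

for all $w\in H^1(\mathbb R^2_+)^3$. Near $0$, $\pi$ is the pressure times a positive Jacobian.

Let $a_0$ be the form in (7) with coefficients $\mathcal A_0$ frozen at $x=y=0$. Apply the coercivity from Section 3 to $w(x/r,y/r)\vartheta((z-z_0)/\sqrt r)$, with a bump function $\vartheta$, and let $r\to0$. This gives $a_0(w,w)\gtrsim\|\nabla w\|^2$.

Fourier transform $a_0$ in $x$. For $\xi=\pm1$, let $U_\pm(y)$ minimize it among the profiles whose normal component is $1$ at $y=0$. These profiles decay exponentially and depend smoothly on $\mathcal A_0$. By complex conjugation the two minima have the same value $\Lambda_0\gtrsim1$.

With $\langle\xi\rangle=(1+\xi^2)^{1/2}$, define

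$$
\widehat{\mathcal Pg}(\xi,y)=U_{\operatorname{sgn}\xi}(\langle\xi\rangle y)\,\hat g(\xi).
$$

Then $\gamma\mathcal Pg=g$, and $\mathcal P:H^r(\mathbb R)\to H^{r+1/2}(\mathbb R^2_+)$ is bounded for $\frac12\le r\le\frac32$. Since $\langle\xi\rangle-|\xi|=O(\langle\xi\rangle^{-1})$, for $g$ tame in $H^{1/2}$ we have

$$
a_0(\mathcal Pg,w)=\Lambda_0\langle Lg,\gamma w\rangle+\text{mild},\qquad L=(1-\partial_x^2)^{1/2}.\tag{8}
$$

The singular functions are $\zeta_+=x^{1/2}e^{-x}1_{x>0}$ and $\zeta_-=|x|^{-1/2}e^x1_{x<0}$.

**Lemma 5.** *Let $v$ be supported in $\operatorname{supp}\chi_0$ and satisfy (7). Assume that $v$, $x\partial_xv$ and $y\nabla v$ are tame in $H^1$. Then there is a tame scalar function $K(t,z)$ such that*

$$
v-K\mathcal P\zeta_+,\qquad\gamma v-K\zeta_+,\qquad\pi+\tfrac12\Lambda_0K\zeta_-
$$

*are tame in $H^2(\mathbb R^2_+)$, $H^{3/2}(\mathbb R)$ and $H^{1/2}(\mathbb R)$, respectively.*

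*Proof.* Since $\mathcal A^{yy}$ is invertible, the equation shows that $x\partial_y^2v$ is tame in $L^2$. Hence $(\mathcal A-\mathcal A_0)\nabla v$ is tame in $H^1$, and we may replace the form in (7) by $a_0$.

Put $g=\gamma v$ and $v_0=v-\mathcal Pg$. Then $\gamma v_0=0$, and $a_0(v_0,\cdot)$ is mild on $\{\gamma w=0\}$. On that space the form $a_0+(\cdot,\cdot)$ is coercive and translation invariant in $x$. Its inverse maps data $(F,H)\in L^2\times H^1$ to $H^2$ and depends smoothly on $\mathcal A_0$. So $v_0$ is tame in $H^2$. For general $w$, equations (7) and (8) now give

$$
Lg=\Lambda_0^{-1}\pi+h,\qquad h\text{ tame in }H^{1/2}(\mathbb R).
$$

Factor $L=(1-\partial_x)^{1/2}(1+\partial_x)^{1/2}$. Powers of $1\pm\partial_x$ preserve support in $\{\pm x\ge0\}$. Therefore

$$
(1+\partial_x)^{1/2}g=1_{x>0}\,q,\qquad q=(1-\partial_x)^{-1/2}h\ \text{ tame in }H^1 .
$$

The function $1_{x>0}(q-q(0)e^{-x})$ is tame in $H^1(\mathbb R)$, and $(1+\partial_x)^{1/2}\zeta_+=\Gamma(\frac32)1_{x>0}e^{-x}$. With $K=q(0)/\Gamma(\frac32)$, this proves the assertion for $g$. Applying $\mathcal P$ proves it for $v$. Finally, the identity

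$$
(1-\partial_x)^{1/2}(1+\partial_x)^{-1}=(1-\partial_x)^{-1/2}\big(2(1+\partial_x)^{-1}-1\big),
$$

applied to the Dirac mass, shows that $L\zeta_++\frac12\zeta_-\in H^{1/2}$. This gives the assertion for $\pi$. ∎

Let $K[\varphi]$ be the coefficient for $v=\chi_0u[\varphi]$. Since $H^{3/2}(\mathbb R)\subset C^{3/4}$, for small $x>0$ we have

$$
g=K[\varphi]\,\zeta_++g_*,\qquad g_*=O(x^{3/4}).\tag{9}
$$

This expansion may be differentiated in the parameters, with tame bounds.

**Lemma 6.** *If $K[\varphi]\equiv0$, then all $Z^\alpha u$ are tame in $H^2$. The functions $g,\pi$ are continuous and vanish at $x=0$, and there is a tame $K_1(t,z)$ with*

$$
\begin{aligned}
\partial_xg&=K_1x^{1/2}+O(x^{3/4}),&&x>0,\\
\partial_x\pi&=-\tfrac12\Lambda_0K_1|x|^{-1/2}+O(|x|^{-1/3}),&&x<0.
\end{aligned}\tag{10}
$$

*These expansions may be differentiated in $t,z$, with tame bounds.*

*Proof.* By Lemma 5, $u$ is tame in $H^2$. Suppose this holds for all $v=Z^\alpha u$ with $|\alpha|\le j$, and let $Z$ be one of $x\partial_x$, $y\partial_x$, $y\partial_y$. The commutator terms in the equation for $\chi_0Zv$ are then mild, so Lemma 5 applies with some coefficient $K'$.

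For the last two fields the trace vanishes, so $K'=0$. For $Z=x\partial_x$, integration gives $\gamma v=2K'x^{1/2}+O(x^{3/4})$. Since $v\in H^2$, again $K'=0$. This completes the induction.

It follows that $\chi_0\partial_xu$ satisfies the hypotheses of Lemma 5, with pressure $\partial_x\pi$ near $0$. Call its coefficient $K_1$. We obtain the first line of (10), and the second with a remainder $r\in H^{1/2}\subset L^4$. In particular $\partial_x\pi$ is integrable, so $\pi$ is continuous.

For all $j$ we have $(x\partial_x)^j\pi\in L^2$, hence $|(x\partial_x)^jr|\lesssim_j|x|^{-3/2}$. Interpolating with the $L^4$ bound on dyadic intervals, for a fixed large $j$, gives $r=O(|x|^{-1/3})$. ∎

**Remark.** These local arguments need only $\Lambda_0\ne0$ and coercivity on $\{\gamma w=0\}$. By reflection, the latter holds for $|V|<c_S$. The form $a_0$ describes steady plane motion at the speed of the front, so $\Lambda_0$ is a positive multiple of $\Lambda(V)$. Conditions 2 and 3 of Definition 2 force $K_1>0$ and $\Lambda_0K_1>0$. They are thus incompatible with $c_R<|V|<c_S$.

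### 4.2 Dependence of the singularity on the front

Fix a smooth $\theta(t)$ with $\theta=0$ for $t\le t_0/2$ and $\theta=1$ for $t\ge0$. Set

$$
M[\varphi]=\partial_aK[\varphi+a\theta]\big|_{a=0}.
$$

This function is tame. The next result says that multiplication by $M$ is the derivative of $K$, up to an error which vanishes with $K$.

**Theorem 7.** *There is an $m$ with the following property. Let $|\varphi|_m$, $|\delta|_m$ and $\kappa:=|K[\varphi]|_m$ be sufficiently small, and let $\delta=0$ for $t\le0$. Then*

$$
\big|K[\varphi+\delta]-K[\varphi]-M[\varphi]\delta\big|_0\lesssim|\delta|_m\big(|\delta|_m+\kappa^{1/12}\big).\tag{11}
$$

*Moreover, for $t\ge0$ and $r$ in a fixed interval $(0,r_0)$,*

$$
\big|g(t,z,r)-\tfrac23M[\varphi]\,r^{3/2}\big|\lesssim r^{7/4}+\kappa^{2/3}.\tag{12}
$$

*Proof.* At first let $\delta$ be any direction vanishing for $t\le t_0/2$. A dot denotes the derivative along $\varphi+a\delta$ at $a=0$. The tame bounds for the family $\varphi+a\delta/|\delta|_m$ show that, for large $m$, first and second derivatives in $a$ are $O(|\delta|_m)$ and $O(|\delta|_m^2)$ in the norms used below.

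We have $\dot{\mathcal T}_\varphi=Y\mathcal T_\varphi$ with $Y=\delta\chi(1+\varphi\partial_x\chi)^{-1}\partial_x$. The physical equation does not depend on $\varphi$. Hence, for $v\in H^2$ and smooth test functions $w$,

$$
\dot{\mathfrak B}(v,w)+\mathfrak B(Yv,w)+\mathfrak B(v,Yw)=0,\qquad\dot\ell(w)+\ell(Yw)=0.\tag{13}
$$

Write $u=S+u_*$ with $S=\chi_0K\mathcal P\zeta_+$. Then $u_*$ is tame in $H^2$, and $\dot u-Yu_*$ belongs to $C^\infty(J;H^1_\omega)$ and vanishes near $t_0$.

Take smooth $w$ with $\gamma w=0$ near $\overline\omega$. Such test functions are dense, and $Yw$ is of the same kind. From (5), its derivative and (13),

$$
\mathfrak B(\dot u-Yu_*,w)=-\dot{\mathfrak B}(S,w)-\mathfrak B(S,Yw).\tag{14}
$$

We claim that the right side equals $\iint H\cdot Dw$ with $\|H\|+\|\partial_tH\|\lesssim\kappa|\delta|_m$. For the first term take $H=-\dot{\mathcal A}DS$.

For the second term, note that $\hat\zeta_+$ is a multiple of $(1+i\xi)^{-3/2}$. The Fourier representation of $\mathcal P$ therefore shows that $x\nabla^2\mathcal P\zeta_+$ and $y\nabla^2\mathcal P\zeta_+$ are locally in $L^2$, together with their derivatives in $\mathcal A_0$. Also, on $x>0$ the function $L\zeta_+$ agrees with an element of $H^{1/2}(\mathbb R)$.

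Now integrate by parts in $t,z$, freeze the coefficients and use (8). On our test functions, $\mathfrak B(S,\cdot)$ becomes the $(t,z)$-integral of a mild functional. Its data $F,H^i$ may be taken with support in $\{\chi=1\}$, and they and their time derivatives are $O(\kappa)$. Insert $Yw=\delta\partial_xw$ and move $\partial_x$ onto $H^i$. This proves the claim.

By (6) and (14),

$$
\sup_t\|\dot u-Yu_*\|_{H^1}\lesssim\kappa|\delta|_m .
$$

Near the edge the normal trace of this function is $e_\delta=\dot g-\delta\partial_xg_*$. It is also $O(|\delta|_m)$ in $C^1_z(L^2_x)$. Interpolation in $z$ gives

$$
\sup_{t,z}\|e_\delta\|_{L^2(0,r_0)}\lesssim\kappa^{2/3}|\delta|_m.\tag{15}
$$

By (9), $\dot g=\dot K\zeta_++O(|\delta|_mx^{3/4})$. Taking $\delta=\theta$ and integrating $e_\theta$ over $(0,r)$ proves (12).

Now let $\delta=0$ for $t\le0$, so that $\delta\theta=\delta$. Then $\partial_xg_*$ cancels in

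$$
e_\delta-\delta e_\theta=(\dot K-M\delta)\zeta_++O(|\delta|_mx^{3/4}).
$$

Integration over $(0,r)$ and (15) give $|\dot K-M\delta|\,r^{3/2}\lesssim|\delta|_m(\kappa^{2/3}+r^{7/4})$. Choose $r\simeq\kappa^{1/3}$, or let $r\to0$ if $\kappa=0$. Taylor's formula yields (11). ∎

### 4.3 Proof of Theorem A

*Step 1: the starting point.* Let $\bar u=\mathcal Tu^0$ in cases b) and c), and $\bar u(t)=(\mathcal Tu^0)(\min(t,0))$ in case a). Then

$$
\sup_t\|u[\varphi]-\bar u\|_{H^1}\lesssim|\eta|+|\varphi|_m.\tag{16}
$$

By the bounds on parameter derivatives, it suffices to check this for $\varphi=0$. In case a), $u[0]=\bar u$ for $t\le0$, and $\partial_tu[0]$ is bounded. In the other cases, $u[0]-\bar u$ has zero history and a load of size $O(\eta)$ in $C^1(J;L^2)$, so (6) applies.

By (9) the gaps are uniformly Hölder continuous. Thus $g[\varphi]\to\bar g$ uniformly as $\eta,|\varphi|_m\to0$, where $cx^{3/2}\le\bar g\le Cx^{3/4}$ near the edge.

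The upper bound and (9) imply $|K[0]|_0\to0$ as $\eta\to0$. The lower bound and (12), for one fixed small $r$, give $c_1>0$ such that

$$
M[\varphi]\ge c_1\ \text{ for }t\ge0,\qquad\text{whenever }|\eta|,\ |\varphi|_m,\ |K[\varphi]|_m\le c_1.\tag{17}
$$

If $\varphi=0$ for $t\le0$, then $u[\varphi]=\mathcal Tu^0$ and $K[\varphi]=0$ for those times.

*Step 2: iteration.* Take a Schwartz function on $\mathbb R$ supported in $[0,\infty)$, with integral $1$ and vanishing higher moments; compare [20, Ch. VI]. Convolution in $t$ and $z$ at scale $1/R$ gives operators $\mathcal S_R$ which preserve vanishing for $t\le0$. On such functions,

$$
|\mathcal S_Rq|_{s+j}\lesssim R^j|q|_s,\qquad|q-\mathcal S_Rq|_0\lesssim R^{-s}|q|_s .
$$

Put $\tau=25/24$ and $R_n=R_0^{\tau^n}$ with $R_0\ge2$. Starting from $\varphi_0=0$, define

$$
q_n=K[\varphi_n]/M[\varphi_n],\qquad\delta_n=-\mathcal S_{R_n}q_n,\qquad\varphi_{n+1}=\varphi_n+\delta_n,
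$$

with $q_n=0$ for $t\le0$. Suppose $R_0$ is large and $|K[0]|_0\le R_0^{-1}$. We show by induction that $|\varphi_n|_m\le c_1$ and $|K[\varphi_n]|_0\le R_n^{-1}$.

Tameness and (17) give, for the preceding steps $j<n$,

$$
1+|\varphi_{j+1}|_{s+m}\le C_sR_j^m(1+|\varphi_j|_{s+m}).
$$

Hence $1+|\varphi_n|_{s+m}\le C_s^nR_n^{24m}\le C_s'R_n^{l}$, where $l=24m+1$ is independent of $s$, and $C_s'$ is independent of $R_0$ and $n$. Consequently $|K[\varphi_n]|_s\lesssim_sR_n^l$ for all $s$.

Interpolation with the bound in $|\cdot|_0$ gives $|K[\varphi_n]|_j\lesssim_jR_n^{-99/100}$ for every $j$. So (17) applies to $\varphi_n$, and in the same way

$$
|q_n|_s\lesssim_sR_n^l,\qquad|\delta_n|_j\lesssim_jR_n^{-99/100}.\tag{18}
$$

By (11), with $s=l+2$,

$$
|K[\varphi_{n+1}]|_0\lesssim R_n^{-2}+R_n^{-\frac{99}{100}\cdot\frac{13}{12}} .
$$

Since $\frac{99}{100}\cdot\frac{13}{12}>\tau$, the left side is at most $R_{n+1}^{-1}$ for large $R_0$. Summing (18) gives $|\varphi_{n+1}|_m\le c_1$, which closes the induction.

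Thus $\varphi_n\to\varphi$ in $C^\infty$, with $K[\varphi]=0$ and $\varphi=0$ for $t\le0$. By Step 1 we may let $R_0\to\infty$ as $\eta\to0$. Then $\varphi\to0$ in $C^\infty$.

*Step 3: the contact inequalities.* By Lemma 6, uniformly in $\eta$,

$$
g=\tfrac23K_1x^{3/2}+O(x^{7/4})\quad(x>0),\qquad\pi=\Lambda_0K_1|x|^{1/2}+O(|x|^{2/3})\quad(x<0).
$$

Comparing $g$ with $\bar g$ at a fixed small $x$ shows that $K_1$ is bounded below by a positive constant. Hence condition 3 of Definition 2 holds in a fixed neighborhood of the front.

Outside this neighborhood, (16) and Lemma 4 imply $u[\varphi]-\bar u\to0$ in $C^1$ in space, uniformly in time. The strict inequalities for $\bar u$ therefore persist for small $\eta$. Condition 1 holds because $|\varphi|_1$ is small, and condition 2 follows from Lemma 6. So $\mathcal T_\varphi^{-1}u[\varphi]$ is a regular solution.

In case c), Lemma 6 bounds $\partial_t^2u^\rho$ in $L^\infty(J;L^2)$ uniformly in $\rho$. At each time $u^\rho$ solves the static contact problem with load $f-\rho\,\partial_t^2u^\rho$. That coercive variational inequality depends Lipschitz continuously on the load, so $\|u^\rho-u^0\|_{H^1}\lesssim\rho$. ∎

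## 5 Stability and numerical approximation

### 5.1 Energy in a moving frame

We rescale time so that $\rho=1$, and write $u'=\partial_tu$. The *energy class* consists of those $u$ for which $(u,u')$ is weakly continuous from $[0,T]$ to $H^1_D\times L^2$. Set

$$
\|u\|_E^2=\|u\|_{H^1}^2+\|u'\|^2,\qquad\mathcal B_t(u,v)=\big[(u',v)\big]_0^t+\int_0^ta(u,v)-(u',v').
$$

Let $b$ be slow, $k\ge0$ and $X_k=X+k$. Since $b$ is tangential, integration by parts gives, for smooth $u$,

$$
\mathcal B_t(u,X_ku)=\big[E(u)\big]_0^t+\int_0^tQ(u)=:\mathcal W_t(u).\tag{19}
$$

Here $Q$ is a quadratic form with $|Q(u)|\lesssim\|u\|_E^2$, and

$$
E(u)=\tfrac12\|u'\|^2+\tfrac12a(u,u)+(u',X_ku-u')+C\|u\|^2 .
$$

Completing the square and using Lemma 1, we get $E(u)\simeq\|u\|_E^2$ for large $C$. The expression $\mathcal W_t(u)$ makes sense on the whole energy class. Define

$$
\mathcal R_t(v)=\mathcal B_t(u,v)-\int_0^t(f,v),\qquad W_t=\mathcal W_t(u)-\int_0^t(f,X_ku).
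$$

For smooth $u$ with traction $-pN$ as in (1), these equal $\iint p\,\gamma v$ and $\iint p\,X_kg$. Double integrals in this section are over $(0,t)\times\Gamma$.

**Definition 8.** A *weak solution* is a function $u$ in the energy class such that $\gamma u\ge0$ and, for all $t$, $\mathcal R_t(u)=0$ and $\mathcal R_t(v)\ge0$ for every $v$ in the energy class with $\gamma v\ge0$. It is *admissible* if $W_t\le0$ for almost every $t$, for each slow $b$.

Since $\mathcal R_t(u)=0$, admissibility does not depend on $k$. For $b=0$ it is the usual energy inequality.

**Lemma 9.** *Let $u$ be in the energy class and continuous at $t=0$ in the energy norm. Assume $\mathcal R_t(v)=\iint p\,\gamma v$ with $p\in L^2$.*

*a) If $u$ is a weak solution and $g\in H^1((0,T)\times\Gamma)$, then $W_t=0$ for almost every $t$.*

*b) If $p=g_-/\varepsilon$ and $\Pi=g_-^2/(2\varepsilon)$, then for almost every $t$*

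$$
W_t=-\Big[\int_\Gamma\Pi\Big]_0^t+\iint(\operatorname{div}_\Gamma b-2k)\,\Pi.\tag{20}
$$

*Proof.* The term with $k$ is $k\iint pg$, so let $k=0$. Pass to the frame $\mathcal T$, in which $X=\partial_t$, and test with

$$
\vartheta(t)\,\frac{u(t+h)-u(t-h)}{2h},\qquad\vartheta\in C_c^\infty(0,T).
$$

In the volume terms containing $\vartheta\mathcal A$, symmetry transfers the difference quotient onto that coefficient. The term containing $\vartheta'$ converges because $u'\in L^2$. The limit is a continuous quadratic form on space-time $H^1$, so it is identified by (19).

In case a) the boundary term converges to the integral of $\vartheta\,p\,Xg$. This vanishes because $pg=0$ and $Xg=0$ almost everywhere on $\{g=0\}$.

In case b), $p$ times the difference quotient of $g$ equals the difference quotient of $-\Pi$, up to $O(|g(t\pm h)-g(t)|^2/(\varepsilon h))$. The integral of this error tends to zero, by the trace inequality $\|\gamma v\|^2_{L^2(\Gamma)}\lesssim\|v\|\,\|v\|_{H^1}$.

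This proves both identities up to a constant. Continuity at $t=0$ shows that the constant is zero. ∎

In particular, regular solutions are admissible and satisfy the energy balance exactly.

We call a function as in Lemma 9b) a *penalty solution*. Such solutions exist for all finite-energy data by Galerkin's method and compactness of the trace. Their continuity at $t=0$ follows from the energy inequality.

For a finite-dimensional space $S_h\subset H^1_D$, the *moving mesh approximation* is the function $u$ with $\mathcal Tu\in C^2([0,T];S_h)$ such that

$$
\mathcal R_t(v_h)=\iint\varepsilon^{-1}g_-\,\gamma v_h\qquad\text{whenever }\mathcal Tv_h\in C^1([0,T];S_h).\tag{21}
$$

This is a Lipschitz system of ordinary differential equations, uniquely solvable for given initial data. It satisfies (20), because $X_ku$ is a test function.

### 5.2 The stability estimate

Let $U$ be a regular solution with load $F$, gap $G$ and pressure $P$. Since $V<c_R$, we can choose a slow field with

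$$
b\cdot\nu>V\quad\text{on the front of }U.\tag{22}
$$

**Theorem 10.** *Assume (22), and let $0<s<\frac12$. Let $u$ be an admissible weak solution, a penalty solution or a solution of (21), with load $f$. Then*

$$
\sup_t\|u-U\|_E^2\lesssim\|(u-U)(0)\|_E^2+\int_\Gamma(Pg_++\Pi)(0)+\|f-F\|^2_{L^1(0,T;L^2)}+\varepsilon^{2s}+e_h.
$$

*For weak solutions $\Pi=\varepsilon=e_h=0$, and for penalty solutions $e_h=0$. For (21),*

$$
e_h=\inf_{v_h}\Big(\sup_t\|X_kU-v_h\|_E^2+\varepsilon^{-1}\|\gamma(X_kU-v_h)\|^2_{L^2((0,T)\times\Gamma)}\Big).
$$

*The constant and $k$ are independent of $u$, $S_h$ and $\varepsilon\le1$.*

*Proof.* Lemma 6 applies to $U$, with $\varphi=0$ and $K_1>0$. In those coordinates, (22) says that the coefficient of $\partial_x$ in $X$ is positive near the front. By (10), $XG\ge0$ and $XP\le0$ there. Elsewhere each of $G$ and $P$ is smooth and either locally zero or bounded below. For large $k$, therefore,

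$$
X_kG\ge0,\qquad P^*:=-XP+(k-\operatorname{div}_\Gamma b)P\ge0,\qquad2k\ge\operatorname{div}_\Gamma b.\tag{23}
$$

Moreover $P^*\in L^\infty(0,T;L^q(\Gamma))$ for all $q<2$.

For smooth $u$, the equation for $U$ and integration by parts on $\Gamma$ give

$$
\mathcal B_t(U,X_ku)=\int_0^t(F,X_ku)+\Big[\int_\Gamma Pg\Big]_0^t+\iint P^*g .
$$

Adding $\mathcal B_t(u,X_kU)$ gives a formula for the polarization of $\mathcal W_t$ at $(u,U)$. It is linear in $u$ and stable under bounded, pointwise weak convergence of $(u,u')$. So it extends to the energy class. With $w=u-U$ and $P\,X_kG=0$, we obtain

$$
\mathcal W_t(w)+\Big[\int_\Gamma Pg\Big]_0^t+\iint P^*g=W_t-\mathcal R_t(X_kU)+\int_0^t(f-F,X_kw).\tag{24}
$$

For an admissible weak solution, $g\ge0$ and $W_t\le0$, and $\mathcal R_t(X_kU)\ge0$ by (23). Since $E(w)\simeq\|w\|_E^2$, Gronwall's lemma proves the estimate.

For a penalty solution we still have $\mathcal R_t(X_kU)\ge0$, and $W_t\le-[\int_\Gamma\Pi]_0^t$ by (20). It remains to bound the terms containing $g_-$. First, $Pg_-\le\frac12\Pi+\varepsilon P^2$. Second, $g_-\le|\gamma w|$, and $\gamma:H^1(\Omega)\to L^4(\Gamma)$ is bounded. Hölder's and Young's inequalities give

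$$
\int_\Gamma P^*g_-\lesssim\|g_-\|_{L^2}^{2s}\|g_-\|_{L^4}^{1-2s}\lesssim\varepsilon^s\Big(\int_\Gamma\Pi\Big)^s\|w\|_E^{1-2s}\lesssim\varepsilon^{2s}+\int_\Gamma\Pi+\|w\|_E^2 .
$$

Now apply Gronwall's lemma to $\|w\|_E^2+\int_\Gamma\Pi$.

For (21), put $e=X_kU-v_h$ and $p=g_-/\varepsilon$. The discrete equation, the equation for $U$ and $p\,X_kG\ge0$ give

$$
-\mathcal R_t(X_kU)\le\iint(p-P)\,\gamma e-\mathcal B_t(w,e)+\int_0^t(f-F,e).
$$

Here $|(p-P)\gamma e|\lesssim\Pi+\varepsilon+\varepsilon^{-1}|\gamma e|^2$, and $|\mathcal B_t(w,e)|\lesssim\sup_{[0,t]}\|w\|_E\,\sup_{[0,t]}\|e\|_E$. Young's inequality and the same Gronwall argument finish the proof. ∎

*Proof of Theorem B and Corollary C.* Theorem B and the rate for the penalty method are special cases of Theorem 10.

For finite elements we take any field $b$ satisfying (22), and assume the usual approximation property. That is, there are linear maps $I_h:L^2\to S_h$ with

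$$
\|v-I_hv\|_{H^j}\lesssim h^{r-j}\|v\|_{H^r},\qquad j=0,1,\quad j\le r\le2,\quad r\ne\tfrac12,
$$

where $v|_{\Gamma_D}=0$ if $r>\frac12$. As initial data take $u(0)=I_hU(0)$ and $Xu(0)=I_hXU(0)$. For $\varepsilon\simeq h$ the initial terms in Theorem 10 are $O(h^{3/2})$.

By the proof of Lemma 6, near the front $\partial_xU-K_1\mathcal P\zeta_+$ is smooth in $(t,z)$ with values in $H^2$. Also $\mathcal P\zeta_+\in H^{1+s}$ for $s<\frac12$. Hence $\mathcal TX_kU\in C([0,T];H^{1+s})\cap C^1([0,T];H^s)$.

The choice $v_h=\mathcal T^{-1}I_h\mathcal TX_kU$ and the trace inequality give $e_h\lesssim h^{2s}(1+h/\varepsilon)$. For $\varepsilon\simeq h$ the error is therefore $O(h^s)$. ∎
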